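\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{DEF}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\A{\mathcal A}
\def\K{\mathcal K}
\def\cE{\mathcal E}
\def\cS{\mathcal S}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cF{\mathcal F}
\def\U{\mathcal U}
\def\T{\mathbf T}
\def\one{\mathbf 1}
\def\ep{\varepsilon}
\def\om{\omega}
\def\sig{\sigma}
\def\ab{{\alpha\beta}}
\def\dist{\operatorname{dist}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title[A criterion for integro-differential homogenization]{A Necessary and Sufficient Condition for Stochastic Homogenization of Nonlinear Integro-Differential Equations}
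\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the ellipticity classes in which nonlocal Bellman--Isaacs equations of order $\sig\in(0,2)$ homogenize in every stationary ergodic environment. The kernels are symmetric, nondegenerate, and bounded above by a multiple of the kernel of the fractional Laplacian. Their long jumps are assumed to have a scaling limit. Homogenization then holds if and only if the extremal operator of the class is bounded from $\dot H^\sig\cap\dot H^2$ to $L^2$. Neither homogeneity of the kernels nor uniqueness of solutions is required. For dilation invariant classes the same condition is equivalent to an Aleksandrov--Bakelman--Pucci estimate. As an application, kernels with bounded $q$-variation along rays homogenize in all such environments exactly when $q<2$.
\end{abstract}

\maketitle

\section{Introduction And Main Result}

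\subsection{A Brief Introduction}
This paper concerns the limit as $\ep\to0$ of viscosity solutions of
\begin{equation}\label{main}
\begin{cases}
F^\ep(u^\ep,x,\om)=0&\text{in }D,\\
u^\ep=g&\text{on }\R^n\setminus D,
\end{cases}
\end{equation}
where $n\ge1$, $0<\sig<2$, $\delta u(x,y)=u(x+y)+u(x-y)-2u(x)$, and
\begin{equation}\label{operator}
F^\ep(u,x,\om)=\inf_\alpha\sup_\beta\Big\{f^\ab\Big(\frac x\ep,\om\Big)+\int_{\R^n}\delta u(x,y)\,a^\ab\Big(\frac x\ep,\frac y\ep,\om\Big)\frac{dy}{|y|^{n+\sig}}\Big\}.
\end{equation}
The coefficients are stationary and ergodic in their first variable.

If $a^\ab$ is homogeneous of degree zero in $y$, this is the problem studied by Schwab \cite{Sch13}. Assuming uniqueness for \eqref{main}, he proved homogenization when $a^\ab=y^TA^\ab y/|y|^2$. He also treated all homogeneous $a^\ab$ with values in $[\lambda,\Lambda]$, conditionally on a conjectured ``comparison with measurable ingredients''. The conjecture, which is stated without homogeneity, was disproved by Jiang and Xu \cite{JX}. On the other hand, Hao and Zhang \cite{HZ} have proved an estimate of the required type for kernels that are homogeneous up to an error of power type. Our purpose is to locate the exact boundary, both for the comparison result and for homogenization itself.

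Fix $0<\lambda<\Lambda$. Let $\A$ be the set of even $a\in L^\infty(\R^n)$ such that
\[
0\le a\le\Lambda,\qquad \fint_{B_{2r}\setminus B_r}a\ge\lambda\quad\text{for all }r>0.
\]
We call its elements kernels. For $a\in\A$ and a nonempty set $\K\subset\A$, put
\[
L_au(x)=\int_{\R^n}\delta u(x,y)\frac{a(y)}{|y|^{n+\sig}}dy,\qquad M^+_\K u=\sup_{a\in\K}L_au,\qquad M^-_\K u=\inf_{a\in\K}L_au.
\]
The deciding condition is that, for some $C_\star$ and all $u\in H^\infty=\bigcap_kH^k(\R^n)$,
\begin{equation}\label{star}\tag{$\star$}
\norm{M^+_\K u}_{L^2}\le C_\star\big(\norm{(-\Delta)^{\sig/2}u}_{L^2}+\norm{\Delta u}_{L^2}\big).
\end{equation}
The constant $C_\star$ may be arbitrarily large. Because of the term $\norm{\Delta u}_{L^2}$, the condition places no restriction on jumps of bounded length.

\subsection{Main Theorems and Propositions}
A \emph{$\K$-environment} is a stationary ergodic family of coefficients, with kernels in $\K$, that satisfies (A1)--(A3) of Section \ref{assumptions}. Throughout, $D$ is a bounded open set with a uniform exterior ball condition, and $g$ is bounded and uniformly continuous. Problem \eqref{main} always has a maximal and a minimal solution (Lemma \ref{perron}).

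\begin{thm}[Sufficiency]\label{thm:suff}
Let $\K\subset\A$ satisfy \eqref{star}. For every $\K$-environment there are a set $\tilde\Omega$ of full measure and a nonrandom, translation invariant operator $\bar F$ with the following property. For all $\om\in\tilde\Omega$ and all $D$ and $g$, the maximal solution of \eqref{main} converges uniformly to the unique solution of
\begin{equation}\label{eff}
\bar F(\bar u,x)=0\ \text{ in }D,\qquad \bar u=g\ \text{ on }\R^n\setminus D.
\end{equation}
The operator $\bar F$ is elliptic with respect to the class $\K_\infty$ defined in (A3). The same statement holds for minimal solutions, with a possibly different $\bar F$. In particular, if \eqref{main} is uniquely solvable, then its solutions homogenize.
\end{thm}

\begin{thm}[Necessity]\label{thm:nec}
Let $\K\subset\A$ be convex and closed in the $L^\infty$ norm, and suppose that $a(R\,\cdot)$ has a weak-$*$ limit as $R\to\infty$ for each $a\in\K$. If \eqref{star} fails, then there are a linear $\K$-environment, a nonrandom sequence $\ep_k\to0$ and $c>0$ such that, almost surely, all solutions of \eqref{main} with $D=B_1$ and $g=0$ satisfy
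\[
(-1)^ku^{\ep_k}(0)\ge c\quad\text{for all large }k.
\]
Hence, for such a class, every $\K$-environment homogenizes if and only if \eqref{star} holds.
\end{thm}

\begin{thm}[Comparison With Measurable Ingredients]\label{thm:abp}
Let $\K\subset\A$ be invariant under the dilations $a\mapsto a(r\,\cdot)$, $r>0$. Consider viscosity solutions of
\begin{equation}\label{cmi}
M^+_\K v\ge-G\ \text{ in }B_1,\qquad v\le0\ \text{ on }\R^n\setminus B_1,
\end{equation}
where $0\le G\in C(\bar B_1)$. The following are equivalent, and each is equivalent to \eqref{star}.
\begin{enumerate}
\item[(i)] $\norm{M^+_\K u}_{L^2}\le C\norm{(-\Delta)^{\sig/2}u}_{L^2}$ for some $C$ and all $u\in H^\infty$.
\item[(ii)] For some $p<\infty$ and $C$, \eqref{cmi} implies $\sup v\le C\norm G_{L^p(B_1)}$.
\item[(iii)] If $(v_k,G_k)$ satisfy \eqref{cmi}, $G_k\le1$ and $|\{G_k>0\}|\to0$, then $\sup v_k^+\to0$.
\end{enumerate}
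\end{thm}

The criterion can be checked in practice. The $q$-variation of a function $h$ on $(0,\infty)$ is $V_q(h)=\sup(\sum_i|h(r_{i+1})-h(r_i)|^q)^{1/q}$, the supremum being over finite increasing sequences. Fix $V>0$. For $1\le q<\infty$, let $\mathcal V_q$ consist of the $a\in\A$ that have a representative with $V_q(r\mapsto a(r\theta))\le V$ for almost every $\theta\in S^{n-1}$.

\begin{cor}\label{cor}
Every $\mathcal V_q$-environment homogenizes if and only if $q<2$. Statements (i)--(iii) of Theorem \ref{thm:abp} hold for $\mathcal V_q$ if and only if $q<2$.
\end{cor}

\begin{rem}
Homogeneous kernels have zero variation along rays and satisfy (A3) trivially. Both families in \cite{Sch13} lie in $\A$, the quadratic one after replacing $\lambda$ by $\lambda/n$. Thus Corollary \ref{cor} gives Theorems 1.1 and 1.2 of \cite{Sch13} with no conjecture. (We make explicit the continuity of the operator and the regularity of $\partial D$ on which the viscosity theory used there relies.) The corollary also covers kernels that are monotone along rays, such as $c_1(x,\om)+c_2(x,\om)e^{-|y|/r(x,\om)}$, with no bound or moment condition on the random length $r$.
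\end{rem}

\begin{rem}
Symmetry and the pointwise upper bound in the definition of $\A$ are standing assumptions. We do not determine the best exponent $p$ in Theorem \ref{thm:abp}.
\end{rem}

The main step toward the positive results is the construction of small smooth barriers. We write $\K^\ep=\{a(\cdot/\ep):a\in\K\}$.

\begin{prop}[Small Barriers]\label{prop:barrier}
Let $\K\subset\A$ satisfy \eqref{star} and let $B$ be a ball. There are $p<\infty$ and $C$ such that, for every $\ep>0$ and every bounded upper semicontinuous $G\ge0$ supported in $\bar B$, some $h\in C_c^\infty(\R^n)$ satisfies
\[
M^+_{\K^\ep}h\le-G\ \text{ in }B,\qquad 0\le h\le C\norm{G^\ep}_{L^p(\R^n)},\qquad\text{where }G^\ep(x)=\sup_{B_\ep(x)}G.
\]
\end{prop}

\subsection{Organization of The Paper}
Section \ref{sec:back} reviews earlier work and outlines the argument. Section \ref{sec:barrier} proves Proposition \ref{prop:barrier}, and Sections \ref{sec:corr} and \ref{sec:conv} deduce Theorem \ref{thm:suff}. Theorems \ref{thm:nec} and \ref{thm:abp} are proved in Section \ref{sec:nec}, and Corollary \ref{cor} in Section \ref{sec:var}. Facts valid for the whole class $\A$ are gathered in Section \ref{sec:app}.

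\subsection{Assumptions}\label{assumptions}
A $\K$-environment is defined by three requirements.

\textbf{(A1) Stationary ergodic.} The group $(\tau_x)_{x\in\R^n}$ is a jointly measurable, measure preserving, ergodic action on a probability space $(\Omega,\P)$, and
\[
f^\ab(x+x',\om)=f^\ab(x,\tau_{x'}\om),\qquad a^\ab(x+x',\cdot,\om)=a^\ab(x,\cdot,\tau_{x'}\om).
\]

\textbf{(A2) Ellipticity.} We have $|f^\ab|\le C_0$ and $a^\ab(x,\cdot,\om)\in\K$. For each $\phi\in C_b^2(\R^n)$, the function $F^1(\phi,x,\om)$ is continuous in $x$ and measurable in $\om$. No modulus of continuity is prescribed.

\textbf{(A3) Limit of the long jumps.} There are kernels $a^\ab_\infty(x,\cdot,\om)$ such that, for each $\om$ and $z\in L^1(\R^n)$,
\[
\int z(y)\,a^\ab(x,Ry,\om)\,dy\to\int z(y)\,a_\infty^\ab(x,y,\om)\,dy\quad\text{as }R\to\infty,
\]
uniformly in $\alpha,\beta$ and locally uniformly in $x$. We let $\K_\infty\subset\A$ be the set of these limits. No rate and no uniformity in $\om$ is assumed. Without a condition of this kind, \eqref{operator} need not have a limit even if its coefficients are independent of $x$ and $\om$.

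\subsection{Notation}
\begin{enumerate}
\item Sub- and supersolutions are bounded and continuous on $\R^n$ unless we say otherwise. The inequality $F(w)\ge l$ in $D$ means that $F(\phi,x)\ge l$ whenever $\phi\in C_b^2$ and $w-\phi$ has a global maximum at $x\in D$. One may equally use bounded test functions that are $C^2$ only near $x$; see \cite{BI}.
\item A cube $Q$ has side $\ell(Q)$, and $sQ$ is its concentric dilate. Dyadic cubes are half open, and those of level $k$ have side $2^{-k}$.
\item Constants $c,C$ depend only on $n,\sig,\lambda,\Lambda$ unless other dependence is indicated.
\end{enumerate}

\section{Background and Main Ideas}\label{sec:back}

\subsection{Background}
The use of an obstacle problem and its contact set to identify the effective operator is due to Caffarelli, Souganidis and Wang \cite{CSW}. Schwab brought it to nonlocal equations and found the appropriate frozen operator \cite{Sch10,Sch13}. Sections \ref{sec:corr} and \ref{sec:conv} follow that scheme and the perturbed test function method of Evans \cite{Ev}. We arrange the argument so that two nonsmooth solutions of \eqref{main} are never compared. For linear stable-like operators in ergodic environments, see \cite{CCKW,KKM}.

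The scheme needs to know that a forcing term supported on a small set has a small effect. Guillen and Schwab \cite{GS} proved this for quadratic kernels, and Kitano \cite{Kit} sharpened their estimate. The closest results to Theorem \ref{thm:abp} are those of \cite{JX} and \cite{HZ}. The counterexample in \cite{JX} inserts oscillations at successively shorter jump lengths. The Krylov estimate in \cite{HZ} holds for kinetic jump processes and allows singular spectral measures, which we do not. It includes homogeneous kernels with values in $[\lambda,\Lambda]$, so we claim no priority for an $L^p$ estimate in that case. Hao and Zhang ask how far their condition of approximate homogeneity can be relaxed \cite[Remark 1.4]{HZ}. Theorem \ref{thm:abp} answers the elliptic form of this question for dilation invariant subclasses of $\A$. Ryu \cite{Ryu} has shown that a linear operator with a uniformly continuous kernel can be unbounded from $H^\sig$ to $L^2$.

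\subsection{Main Ideas For Proposition \ref{prop:barrier}}
By duality, it suffices to show that a nonnegative supersolution $m$ of an adjoint equation cannot concentrate. Doubling and reverse H\"older inequalities for adjoint solutions go back to Bauman \cite{Bau} and Fabes and Stroock \cite{FS}. Recent proofs of maximum principles through the adjoint equation use explicit entropy-type functionals \cite{Loh,HZ}. We have only the abstract inequality \eqref{star} to work with.

Suppose that, inside some cube, $m$ concentrates on a small set $E$. The potential $\psi$ of $\one_E$ for a constant kernel $b$ is uniformly small. The adjoint inequality then shows that the variable operator applied to $\psi$ has an almost nonnegative $m$-average, whereas $L_b\psi$ has a negative one. So the variable kernel gains a fixed amount over $b$. If this happens in $J$ nested generations of cubes, we add the potentials with independent signs. The sum has norm of order $\sqrt J$, while the total gain has order $J$. This contradicts \eqref{star}.

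The difficulty is that the gain is measured by $m$, whereas \eqref{star} refers to Lebesgue measure. We pass from one to the other by reassembling the cubes at random. The bookkeeping is done by a concave extremal function, in the manner of Burkholder \cite{Bur}.

\section{Construction of Small Barriers}\label{sec:barrier}

By scaling we may assume $\bar B\subset Q_0=[0,1)^n$. Let $\cE\subset\A$ be the weak-$*$ closed convex hull of $\K^\ep$. It is compact and metrizable, and it has the same extremal operators as $\K^\ep$. Rescaling \eqref{star} and applying it to $\pm u$ gives
\begin{equation}\label{starscaled}
\big\|\sup_{a\in\cE}|L_au|\big\|_{L^2}\le4C_\star[u],\qquad [u]^2:=\norm{(-\Delta)^{\sig/2}u}_{L^2}^2+\ep^{4-2\sig}\norm{\Delta u}_{L^2}^2.
\end{equation}
Let $B'=B_{100n}$, and let $\pi$ be a finite nonnegative measure on $\bar B'\times\cE$ such that
\begin{equation}\label{adj}
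\int L_a\phi(x)\,d\pi(x,a)\le0\qquad\text{for all }0\le\phi\in C_c^\infty(B').
\end{equation}
By mollification, \eqref{adj} extends to $0\le\phi\in C_c^2(B')$. Denote by $m$ the marginal of $\pi$ in $x$. Our aim is the integrability estimate for $m$ in Lemma \ref{lem:RH}.

\subsection{Doubling and Stopping Cubes}

\begin{lem}\label{lem:doubling}
There is $\gamma\in(0,\sig/4]$, depending only on $n,\sig,\lambda,\Lambda$, such that for all dyadic $R\subset3Q_0$ with $\ell(R)\le1$,
\[
m(3R)\le Cm(R),\qquad \int_R\Big(\frac{\ell(R)}{\dist(x,\partial R)}\Big)^\gamma dm\le Cm(R).
\]
\end{lem}

\begin{proof}
Use $\chi_0((\cdot-x)/4r)$ in \eqref{adj}, with $\chi_0$ from Lemma \ref{lem:explicit}. This gives $m(B_{2r}(x))\le Cm(B_r(x))$ whenever $\bar B_{4r}(x)\subset B'$, and the first inequality follows. In particular, each child of a dyadic cube carries at least a fraction $c$ of its mass. So the descendants of $R$ in the $j$th generation that touch a given face of $R$ have total mass at most $(1-c)^jm(R)$. Summing over $j$ gives the second inequality for small $\gamma$.
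\end{proof}

We may assume $m(Q_0)>0$, so that all dyadic $R\subset Q_0$ have positive mass. Define the density and the mean kernel of $R$ by
\[
m_R=\frac{m(R)}{|R|},\qquad A_R=\frac1{m(R)}\int_{R\times\cE}a\,d\pi\in\cE.
\]
Let $N$ be a large integer, to be fixed in Lemma \ref{lem:gain}. Put $\Theta=2^{n(2N+1)}$, and let $k_0$ be the largest integer with $2^{-k_0-N}\ge\ep$.

For $x\in R$, let $j(x)$ be the first level $k\le k_0$ at which the dyadic subcube of $R$ containing $x$ has density greater than $2^{nN}m_R$. If there is none, put $j(x)=\infty$. We call $R$ \emph{active} if $m(\{j<\infty\})\ge m(R)/4$.

For an active $R$, let $j_*$ be the least level with $m(\{j\le j_*\})\ge m(R)/4$. Let $\mathcal P(R)$ be the partition of $R$ obtained by stopping at level $\min(j(x),j_*)$. Divide each of its cubes into $2^{nN}$ equal subcubes, and call the resulting partition $\cS(R)$. The definitions give three properties.
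\begin{enumerate}
\item[(S1)] If $S\in\cS(R)$ and $S\subset R'\subset R$ with $R'$ dyadic, then $m_{R'}\le\Theta m_R$.
\item[(S2)] The cubes of $\cS(R)$ of the finest level $j_*+N$ carry at least $3/4$ of $m(R)$.
\item[(S3)] Every $S\in\cS(R)$ has $\ell(S)\ge\ep$.
\end{enumerate}

When working in a single active cube we rescale so that $|R|=m(R)=1$. This replaces $\ep$ by $\ep/\ell(R)$ and $\cE$ by a dilate, and it preserves \eqref{starscaled}.

\begin{lem}\label{lem:gain}
For a suitable $N=N(n,\sig,\lambda,\Lambda)$ the following holds. Let $R$ be active with $|R|=m(R)=1$, and let $b\in\cE$. There is $\psi\in H^\infty$ with $[\psi]\le C$ such that
\begin{equation}\label{gain}
\sum_{S\in\cS(R)}m(S)\fint_S\big(L_{a_S(x)}\psi(x)-L_{b_S(x)}\psi(x)\big)\,dx\ge\frac18
\end{equation}
for all simple functions $a_S,b_S:S\to\cE$ with $\fint_Sa_S=A_S$ and $\fint_Sb_S=b$.
\end{lem}

\begin{proof}
Put $\eta=2^{-N}$ and $E=\{j\le j_*\}$. The set $E$ is a union of cubes of $\mathcal P(R)$, with $m(E)\ge1/4$ and $|E|\le\eta^n$. Let $P_t$ be the heat kernel of $L_b$, and set
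\[
\psi=\int_{\ep^\sig}^1P_t*\one_E\,dt,\qquad\text{so that}\qquad -L_b\psi=P_{\ep^\sig}*\one_E-P_1*\one_E.
\]
The symbol of $-L_b$ is comparable to $|\xi|^\sig$, so Plancherel's theorem gives $\psi\in H^\infty$ and $[\psi]\le C$.

\emph{Step 1: the adjoint inequality.} In the notation of Lemma \ref{lem:heat},
\[
w_r*\one_E(x)\le C\min\big\{1,\ \eta/r,\ (r/\dist(x,R))^\sig\big\}.
\]
Integrating \eqref{heat} in $t$ and using \eqref{elem}, we obtain for all $a\in\A$
\[
\norm\psi_{C^{\sig/2}}+\norm{P_1*\one_E}_\infty\le C\eta^\gamma,\qquad |L_a\psi(x)|\le\frac{C\eta^\gamma}{\dist(x,R)^\gamma}\quad(x\notin\bar R).
\]
Take a smooth $0\le\chi\le1$ that equals $1$ on $R$ and is supported in the interior of $3R$. Use $\phi=\chi\,(\norm\psi_\infty-\psi)\ge0$ in \eqref{adj}. Outside $3R$ we have $L_a\phi\ge0$. In $3R$ we have $L_a\phi=-\chi L_a\psi+O(\eta^\gamma)$ by \eqref{product}. Lemma \ref{lem:doubling}, applied to $R$ and its neighbors, now gives
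\begin{equation}\label{step1}
\int_{R\times\cE}L_a\psi\,d\pi\ge-C\eta^\gamma.
\end{equation}

\emph{Step 2: oscillation on the cubes $S$.} For $x\in S\in\cS(R)$, let $d(x)$ be the distance from $x$ to the boundary of the cube of $\mathcal P(R)$ containing $S$. Put $e(x)=(\ell(S)/d(x))^\gamma$, and let $x_S$ be the center of $S$. Then $d(x)\le Cd(x_S)$ on $S$. Since $\gamma<1$, we also have $\fint_Se\le C\inf_Se$. Lemma \ref{lem:doubling}, applied to the cubes of $\mathcal P(R)$, therefore gives
\begin{equation}\label{esmall}
\sum_Sm(S)\fint_Se\,dx\le C\int_Re\,dm\le C\eta^\gamma.
\end{equation}
The function $\one_E$ is constant on $B_{d(x)}(x)$, and $\int L_aP_t=0$. So by \eqref{heat}, with $r=t^{1/\sig}$, the values of $L_aP_t*\one_E$ at $x\in S$ and at $x_S$ differ by at most
\[
Ct^{-1}\min\{1,\ (r/d(x))^\sig,\ \ell(S)/r\}.
\]
By \eqref{elem} it follows that
\begin{equation}\label{osc}
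|L_a\psi(x)-L_a\psi(x_S)|\le Ce(x)\qquad(x\in S,\ a\in\A).
\end{equation}
Likewise, \eqref{heat} and (S3) give $|P_{\ep^\sig}*\one_E-\one_E|\le Ce$ on $R$. Hence
\begin{equation}\label{step2}
-\int_RL_b\psi\,dm\ge m(E)-C\eta^\gamma.
\end{equation}

By \eqref{esmall} and \eqref{osc}, both the left side of \eqref{gain} and $\int_{R\times\cE}(L_a\psi-L_b\psi)\,d\pi$ lie within $C\eta^\gamma$ of $\sum_Sm(S)(L_{A_S}-L_b)\psi(x_S)$. By \eqref{step1} and \eqref{step2}, the left side of \eqref{gain} is thus at least $1/4-C\eta^\gamma$. Choose $N$ so that $C\eta^\gamma\le1/8$.
\end{proof}

\subsection{A Concave Extremal Function}
Fix $\kappa>0$. Given a cube $Q$ and $A\in\cE$, a \emph{trial pair} for $(Q,A)$ is a random pair $(u,a)$ taking finitely many values, where $u\in H^\infty$, $a:Q\to\cE$ is a simple function, and
\[
\E u=0,\qquad \E\fint_Qa(x)\,dx=A.
\]
This auxiliary randomness is unrelated to $\Omega$. The \emph{value} of the pair is
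\[
\E\Big(\fint_QL_{a(x)}u(x)\,dx-\frac\kappa{|Q|}[u]^2\Big).
\]
Let $\U(\ell(Q),A)$ be the supremum of these values. It does not depend on the position of $Q$, and it is unchanged by the rescaling described above. Taking $u=0$ for the lower bound, and using \eqref{starscaled} and Cauchy--Schwarz for the upper bound, we get
\begin{equation}\label{Ubound}
0\le\U\le4C_\star^2/\kappa.
\end{equation}
This is the only use of \eqref{star} in the proof.

Choosing at random between two trial pairs shows that $\U$ is concave in $A$. Trial pairs can also be \emph{glued}. Given independent trial pairs $(u_S,a_S)$ on the cubes of a finite partition of $Q$, set $u=\sum u_S$ and $a=a_S$ on $S$. All cross terms have zero expectation, because the pairs are independent and $\E u_S=0$. So the value of $(u,a)$ is the volume weighted mean of their values. In particular, $\U(2\ell,A)\ge\U(\ell,A)$.

Write $\U_R=\U(\ell(R),A_R)$.

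\begin{lem}\label{lem:drop}
For a suitable $\kappa=\kappa(n,\sig,\lambda,\Lambda)$, every active $R$ satisfies
\[
m(R)\,\U_R\ge\sum_{S\in\cS(R)}m(S)\,\U_S+\frac{m(R)}{64\Theta}.
\]
\end{lem}

\begin{proof}
Normalize $|R|=m(R)=1$. Let $(\nu^*_S)$ be the probability vector obtained by conditioning $(m(S))$ on the cubes of the finest level. By (S2), $\nu_S^*\le2m(S)$. Put $b=\sum_S\nu_S^*A_S$. Monotonicity and concavity of $\U$ give
\begin{equation}\label{filler}
\U(\ell(S),b)\ge\sum_{S'}\nu^*_{S'}\U_{S'}\qquad\text{for every }S\in\cS(R).
\end{equation}
Let $\psi$ be given by Lemma \ref{lem:gain} for this $b$.

For each $S$ choose a nearly optimal trial pair for $(S,A_S)$, called type I, and one for $(S,b)$, called type II. Let $a_S(x)$ and $b_S(x)$ be the expectations of their kernels at $x$.

Now draw a fair sign $s$. If $s=-1$, use type II in every $S$. If $s=1$, use type I in $S$ with probability $m_S/\Theta$ and type II otherwise; this is allowed by (S1). Given $s$, all choices and pairs are independent. Glue the pairs and add $s\psi$ to the resulting function. We obtain a trial pair on $R$ whose mean kernel is
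\[
A'=\sum_S\nu_SA_S,\qquad \nu_S=\frac{m(S)}{2\Theta}+\Big(1-\frac1{2\Theta}\Big)\nu_S^*.
\]

By \eqref{filler}, the glued pairs contribute at least $\sum\nu_S\U_S$ to its value, up to an arbitrarily small error. The glued function has mean zero given $s$, so adding $s\psi$ increases $\E[u]^2$ by exactly $[\psi]^2$. It increases the linear term by
\[
\E\Big(s\int_RL_{a(x)}\psi\,dx\Big)=\frac12\sum_S\frac{m_S}\Theta\int_S(L_{a_S(x)}-L_{b_S(x)})\psi\,dx\ge\frac1{16\Theta},
\]
where we used \eqref{gain}. Since $[\psi]\le C$, we can fix $\kappa$ so that $\kappa[\psi]^2\le1/(32\Theta)$. Then
\[
\U(1,A')\ge\sum_S\nu_S\U_S+\frac1{32\Theta}.
\]
Finally, $(2m(S)-\nu_S)$ is a probability vector, and $A_R=\frac12A'+\frac12\sum_S(2m(S)-\nu_S)A_S$. The lemma follows from concavity.
\end{proof}

\subsection{Higher Integrability and Duality}
Let $m_k$ be the function on $Q_0$ that equals $m_R$ on each dyadic cube $R$ of level $k$.

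\begin{lem}\label{lem:RH}
Let $k_1\ge0$ be the least integer with $\sqrt n\,2^{-k_1}<\ep$. Then
\[
\norm{m_{k_1}}_{L^{1+\delta}(Q_0)}\le Cm(Q_0),
\]
where $\delta>0$ and $C$ depend only on $n,\sig,\lambda,\Lambda,C_\star$.
\end{lem}

\begin{proof}
We have $k_1\le\max(k_0,0)+C$ and $m_{k+1}\le2^nm_k$. So it suffices to assume $k_0\ge0$ and to bound $m_{k_0}$.

Start with any dyadic $Q\subset Q_0$. In each round, replace every active cube $R$ of the current partition by $\cS(R)$. The total mass of the active cubes does not increase from round to round. By Lemma \ref{lem:drop} and \eqref{Ubound}, its sum over all rounds is at most $256\,\Theta C_\star^2m(Q)/\kappa$. After a fixed number $J$ of rounds, the inactive cubes therefore carry at least $3/4$ of $m(Q)$. In each of them, $j=\infty$ on at least $3/4$ of the mass.

By (S1), the subcubes of $Q$ of level at most $k_0$ and density greater than $\Theta^{J+1}m_Q$ thus cover mass at most $(1-9/16)m(Q)\le m(Q)/2$. The maximal such cubes have density at most $\Theta_1m_Q$, where $\Theta_1=2^n\Theta^{J+1}$. Repeating the argument inside them gives
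\[
m\big(\{m_{k_0}>\Theta_1^i\,m(Q_0)\}\big)\le2^{-i}m(Q_0)\qquad(i\ge0).
\]
If $\Theta_1^\delta<2$, it follows that $\int m_{k_0}^{1+\delta}dx=\int m_{k_0}^\delta\,dm\le Cm(Q_0)^{1+\delta}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:barrier}]
We may assume $G\not\equiv0$. Let $p=1+1/\delta$. If $\pi$ satisfies \eqref{adj} and has mass at most one, then
\begin{equation}\label{dual}
\int G\,dm\le\int_{Q_0}G^\ep m_{k_1}\,dx\le C\norm{G^\ep}_{L^p}=:t.
\end{equation}
Let $(\pi,\rho)$ range over pairs of nonnegative measures on $\bar B'\times\cE$ and on $\bar B'$ with total mass one. This is a compact convex set. For $h\in C_c^\infty(B')$ consider
\[
\int(L_ah+G)\,d\pi+\int h\,d\rho.
\]
This expression is affine in $h$, and it is affine and upper semicontinuous in $(\pi,\rho)$. By the minimax theorem \cite{Fan}, $\inf_h$ and $\max_{(\pi,\rho)}$ may be exchanged.

The infimum over $h$ is $-\infty$ unless $\int L_ah\,d\pi=-\int h\,d\rho$ for all $h$. In that case \eqref{adj} holds, and the infimum is at most $t$ by \eqref{dual}. Hence some $h_0\in C_c^\infty(B')$ satisfies $M^+_\cE h_0+G<2t$ and $h_0<2t$ on $\bar B'$.

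Put $h=h_0+2t\chi_{B'}$, with $\chi_{B'}$ from Lemma \ref{lem:explicit}. Then $h\le Ct$, and $M_\cE^+h<-G\le0$ in $B'$. The strict inequality rules out a global minimum in $B'$. Since $h\ge0$ outside $B'$, we conclude that $h\ge0$ everywhere.
\end{proof}

\section{Solving The ``Corrector'' Inequalities}\label{sec:corr}

Assume the hypotheses of Theorem \ref{thm:suff}.

\subsection{The Frozen Operator}
Let $Z$ be the space of even functions in $L^1(\R^n)$. For $\phi\in C_b^2$, let $\cD\phi(x)\in Z$ be the function $y\mapsto\delta\phi(x,y)|y|^{-n-\sig}$. It depends continuously on $x$. For $z,\zeta\in Z$ put $\zeta^R=R^{-n}\zeta(\cdot/R)$ and
\begin{gather*}
H_z(x,\zeta,\om)=\inf_\alpha\sup_\beta\Big\{f^\ab(x,\om)+\int z\,a_\infty^\ab(x,\cdot,\om)+\int\zeta\,a^\ab(x,\cdot,\om)\Big\},\\
F_z^\ep(v,x,\om)=H_z\big(x/\ep,(\cD v(x))^{1/\ep},\om\big).
\end{gather*}
Thus $F_0^\ep=F^\ep$, and each $F_z^\ep$ is elliptic with respect to $\K^\ep$. By (A3),
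\[
X_R(z,\om):=\sup_{R'\ge R,\ |x|\le1,\ \zeta\in Z}\big|H_0(x,z^{R'}+\zeta,\om)-H_z(x,\zeta,\om)\big|\to0\quad\text{as }R\to\infty.
\]
The functions $H_z$ are $\Lambda$-Lipschitz in $\zeta$, and for fixed $x$ the functions $\cD\phi(x)$ are dense in $Z$. So (A2) shows that $H_0$, and then each $H_z$, is continuous in $x$ and measurable in $\om$. By separability, $X_R$ is measurable.

\subsection{The Contact Event}
For $l\in\R$ and an integer $R\ge2$, let $\cC_R(z,l)$ be the set of $\om$ for which some $w$ satisfies
\[
F_z^1(w,\cdot,\om)\ge l\ \text{ in }B_R,\qquad w\le0\ \text{ on }\R^n,\qquad\max_{\bar B_1}w=0.
\]
These sets decrease in $R$ and in $l$. Put $\cC_\infty=\bigcap_R\cC_R$.

To see that $\cC_R$ is measurable, note that we may take for $w$ the obstacle solution of Lemma \ref{perron}. These solutions lie in a fixed compact set of continuous functions. By stability of subsolutions, $\cC_R$ is the preimage of a closed set under the measurable map $\om\mapsto(H_z(\cdot,\zeta_i,\om))_i\in C(\R^n)^{\mathbb N}$, where $(\zeta_i)$ is dense in $Z$.

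\begin{DEF}
We set $\bar H(z)=\sup\{l:\P(\cC_\infty(z,l))>0\}$ and $\bar F(u,x)=\bar H(\cD u(x))$.
\end{DEF}

Using $0$ as a subsolution and as a test function, we find $|\bar H(z)|\le C_0+\Lambda\norm z_{L^1}$. A subsolution of $F^1_{z'}\ge l$ is a subsolution of $F_z^1\ge l+\inf_{\K_\infty}\int(z-z')a$. Therefore
\begin{equation}\label{Hell}
\inf_{a\in\K_\infty}\int(z-z')a\le\bar H(z)-\bar H(z')\le\sup_{a\in\K_\infty}\int(z-z')a.
\end{equation}

Fix a countable dense set $Z_0\subset Z$.

\begin{prop}\label{prop:corr}
There is a set $\tilde\Omega$ of full measure on which the following hold for all $z\in Z_0$, all rational $l$, all rational $\delta>0$ and all balls $B$.
\begin{enumerate}
\item[(a)] If $l<\bar H(z)$, there are $w^\ep$ with $F_z^\ep(w^\ep)\ge l$ in $B$ and $\norm{w^\ep}_\infty\to0$.
\item[(b)] If $l>\bar H(z)$ and $F_z^\ep(w^\ep)\ge l$ in $B$, then $\sup_Bw^\ep\le\sup_{\R^n\setminus B}w^\ep+o(1)$.
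\item[(c)] There are $h^\ep\in C_c^\infty$ with $\norm{h^\ep}_\infty\to0$ such that, for all $\phi,v\in C_b^2$ and all $x\in B$ with $\Lambda\norm{\cD\phi(x)-z}_{L^1}\le\delta$,
\[
F^\ep(\phi+v+h^\ep,x)-2\delta\le F_z^\ep(v,x)\le F^\ep(\phi+v-h^\ep,x)+2\delta.
\]
\end{enumerate}
\end{prop}

\begin{proof}
For any event $E$, the ergodic theorem \cite[Chapter 7]{JKO} says that almost surely, for all balls $B$,
\begin{equation}\label{erg}
|\{x\in B:\tau_{x/\ep}\om\in E\}|\to\P(E)|B|.
\end{equation}
Let $\tilde\Omega$ be the set on which this holds for the countably many events $\cC_R(z,l)$, $\cC_\infty(z,l)$ and $\{X_R(z,\cdot)>\delta\}$, with $R$ an integer.

(a) Let $w^\ep$ be the largest subsolution of $F_z^\ep\ge l$ in $B$ that is nonpositive on $\R^n$. By Lemma \ref{perron}, these functions are equicontinuous and vanish outside $B$. Suppose $x\in B$ and $\tau_{x/\ep}\om\in\cC_\infty(z,l)$. Take $R$ with $B\subset B_{\ep R}(x)$, and rescale the function in the definition of $\cC_R$. It lies below $w^\ep$, so $w^\ep$ has a zero within distance $\ep$ of $x$. Since $\P(\cC_\infty)>0$, \eqref{erg} shows that each ball inside $B$ contains such an $x$ for all small $\ep$. Hence $w^\ep\to0$ uniformly.

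(b) Let $\Sigma_\ep$ be the set of points of $B$ at which some subsolution of $F_z^\ep\ge l$ in $B$ attains its global maximum. If $x\in\Sigma_\ep+B_\ep$ and $B_{\ep R}(x)\subset B$, then $\tau_{x/\ep}\om\in\cC_R(z,l)$. By \eqref{erg},
\[
\limsup_{\ep\to0}|\Sigma_\ep+B_\ep|\le|B|\inf_R\P(\cC_R(z,l))=0.
\]
Apply Proposition \ref{prop:barrier} with $G=C_1\one_{\bar\Sigma_\ep}$, where $C_1>C_0+\Lambda\norm z_{L^1}+|l|$. It gives barriers $h^\ep\ge0$ that tend to zero uniformly.

Since $M^+_{\K^\ep}h^\ep\le0$, the function $w^\ep-h^\ep$ is again a subsolution in $B$. If it had a global maximum at $x\in B$, then $x\in\Sigma_\ep$. Testing $w^\ep$ with $h^\ep$ at $x$ would give
\[
l\le F_z^\ep(h^\ep,x)\le C_0+\Lambda\norm z_{L^1}-C_1<l.
\]
So $\sup_B(w^\ep-h^\ep)\le\sup_{\R^n\setminus B}(w^\ep-h^\ep)$, which proves (b).

(c) This time let $\Sigma_\ep$ be the set of $x\in B$ where
\[
\sup_\zeta|H_0(x/\ep,z^{1/\ep}+\zeta,\om)-H_z(x/\ep,\zeta,\om)|>\delta.
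\]
This supremum never exceeds $2\Lambda\norm z_{L^1}$. If $\ep\le1/R$ and $x\in\Sigma_\ep+B_\ep$, then $X_R(z,\tau_{x/\ep}\om)>\delta$. As before, $|\Sigma_\ep+B_\ep|\to0$. At the points $x$ considered in (c),
\[
|F^\ep(\phi+v,x)-F_z^\ep(v,x)|\le2\delta+G(x),\qquad G=2\Lambda\norm z_{L^1}\one_{\bar\Sigma_\ep}.
\]
The barriers that Proposition \ref{prop:barrier} provides for this $G$ have the required properties.
\end{proof}

\section{The Effective Operator and Proof of Theorem \ref{thm:suff}}\label{sec:conv}

By \eqref{Hell}, $\bar H$ is $\Lambda$-Lipschitz on $Z$. Thus $\bar F(u,x)$ is defined whenever $u$ is bounded and $C^{1,1}$ at $x$, and it is continuous in $x$ where $u$ is $C^2$. It is translation invariant and satisfies
\[
M^-_{\K_\infty}(u-v)\le\bar F(u,\cdot)-\bar F(v,\cdot)\le M^+_{\K_\infty}(u-v).
\]
By Theorem \ref{cited}(ii), \eqref{eff} has at most one solution.

\begin{proof}[Proof of Theorem \ref{thm:suff}]
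Fix $\om\in\tilde\Omega$. By Lemma \ref{perron}, the maximal solutions $u^\ep$ are uniformly bounded and equicontinuous, and they equal $g$ outside $D$. It suffices to show that any uniform subsequential limit $u$ solves \eqref{eff}.

Let $\phi\in C_b^2$ touch $u$ globally at $x_0\in D$, and suppose that the viscosity inequality fails. After adding a small multiple of $\pm(1-e^{-|x-x_0|^2})$ to $\phi$, we may assume that $|u-\phi|$ has a positive lower bound outside each ball about $x_0$. Choose a rational $\delta$ with $0<3\delta<|\bar F(\phi,x_0)|$. Then choose $z\in Z_0$ and a ball $B\Subset D$ about $x_0$ on which $\Lambda\norm{\cD\phi(x)-z}_{L^1}\le\delta$.

Suppose first that $\phi$ touches from above, so that $\bar H(z)<-2\delta$. By Proposition \ref{prop:corr}(c), $F_z^\ep(u^\ep-\phi-h^\ep)\ge-2\delta$ in $B$. Part (b) gives, in the limit,
\[
0=\sup_B(u-\phi)\le\sup_{\R^n\setminus B}(u-\phi)<0,
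\]
a contradiction.

Suppose next that $\phi$ touches from below, so that $\bar H(z)>2\delta$. Take $w^\ep$ from part (a) with $l=2\delta$. By part (c), $\phi^\ep=\phi+w^\ep-h^\ep+s$ satisfies $F^\ep(\phi^\ep)\ge0$ in $B$ for every constant $s$. Fix $0<s<\inf_{\R^n\setminus B}(u-\phi)$. For small $\ep$ in the subsequence, $\phi^\ep<u^\ep$ outside $B$ and $\phi^\ep(x_0)>u^\ep(x_0)$. Then $\max(u^\ep,\phi^\ep)$ is a subsolution of \eqref{main} that exceeds $u^\ep$ at $x_0$. This is impossible, because $u^\ep$ is the largest subsolution.

For minimal solutions, apply the result to $u\mapsto-F^\ep(-u)$. The order of the infimum and the supremum played no role in the proof.
\end{proof}

\section{Necessity and Proof of Theorems \ref{thm:nec} and \ref{thm:abp}}\label{sec:nec}

\subsection{A Periodic Building Block}
When \eqref{star} fails, one can find a function that is almost annihilated by any given finite set of kernels, but not by the rest of the class.

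\begin{lem}\label{lem:block}
There is $c_0=c_0(n,\sig,\lambda,\Lambda)\in(0,1)$ with the following property. Let $\K\subset\A$ violate \eqref{star}, let $\cF\subset\K$ be finite and nonempty, and let $\delta,\rho>0$. Then there are a smooth $u$, a continuous $\theta:\R^n\to[0,1]$, and a continuous map $a$ from $\R^n$ to the convex hull of a finite subset of $\K$, all $\ell\mathbb Z^n$-periodic, such that:
\begin{enumerate}
\item[(i)] $|L_bu|\le\delta$ for all $b\in\cF$;
\item[(ii)] $L_{a(x)}u(x)\ge\theta(x)-\delta$ for all $x$;
\item[(iii)] the set $\{x:\theta=1\text{ on }B_\rho(x)\}$ has density at least $c_0$.
\end{enumerate}
The period $\ell$ may be chosen freely in some interval of positive length.
\end{lem}

\begin{proof}
Let $P_t$ be the heat kernel of a fixed $b_0\in\cF$, and put $T_af=\int_{\rho^\sig}^\infty L_aP_t*f\,dt$. For $u\in H^\infty$ and $f=-L_{b_0}u$ we have $T_af=L_a(P_{\rho^\sig}*u)$. Moreover, $v=u-P_{\rho^\sig}*u$ satisfies
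\[
\big\|\sup_{a\in\A}|L_av|\big\|_{L^2}\le C\norm v_{H^2}\le C(\rho)\big(\norm f_{L^2}+\norm{\Delta u}_{L^2}\big).
\]
Since \eqref{star} fails and $\K$ is weak-$*$ separable, there are finite sets $\mathcal G$ with $\cF\subset\mathcal G\subset\K$ for which
\[
\T=(T_a)_{a\in\mathcal G}:L^2\to L^2(\ell^\infty(\mathcal G))
\]
has arbitrarily large norm $\Gamma$. Below, $C_\cF$ denotes constants that may also depend on the number of elements of $\cF$. No constant depends on $\mathcal G$ or $\rho$.

\emph{Step 1: localization} (cf.\ Journ\'e \cite{Jou}). By \eqref{heat} and \eqref{elem}, the convolution kernel $\mathbf K$ of $\T$ satisfies H\"ormander's condition
\[
\int_{\R^n\setminus3Q}|\mathbf K(x-y)-\mathbf K(x'-y)|_{\ell^\infty}\,dy\le C\qquad(x,x'\in Q)
\]
for every cube $Q$. The vector valued Calder\'on--Zygmund theorem \cite{Gra} bounds the $L^{3/2}$ operator norm of $\T$ by $C(\Gamma+1)$.

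Let $\Gamma_0$ be the supremum of $\fint_Q|\T f|$ over all cubes $Q$ and all $|f|\le\one_{3Q}$. H\"ormander's condition shows that the sharp maximal function of $\T f$ is at most $C(\Gamma_0+1)\norm f_\infty$. Marcinkiewicz interpolation and the Fefferman--Stein inequality \cite{Gra} give
\[
\Gamma\le C(\Gamma+1)^{3/4}(\Gamma_0+1)^{1/4}.
\]
Thus $\Gamma_0\ge c\Gamma$ for large $\Gamma$.

Choose $Q$ and $f$ that nearly attain $\Gamma_0$, and rescale $Q$ to have side one. This dilates the kernels within $\A$ and changes $\rho$; we keep the same notation. By \eqref{heat}, the times $t\ge1$ contribute $O(1)$ to $\T f$. So $\rho<1$, and the operators $T'_af=\int_{\rho^\sig}^1L_aP_t*f\,dt$ satisfy
\[
\int_Q|\T'f|\ge4c_1\Gamma,\qquad\norm{\T'}_{L^2\to L^2(\ell^\infty)}\le2\Gamma,
\]
with $c_1=c_1(n,\sig,\lambda,\Lambda)>0$. The second bound holds because $\T'f=\T f-\T(P_{1-\rho^\sig}*f)$.

\emph{Step 2: correction of $f$} (a duality argument as in Bourgain \cite{Bou}). Let $\mathcal T$ consist of the identity and the $T'_b$, $b\in\cF$. These operators are self-adjoint. Their multipliers are bounded by $C$, so they are uniformly of weak type $(1,1)$. Let
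\[
X=\{h\in L^2:\norm{Th}_\infty\le1\text{ for all }T\in\mathcal T\}.
\]
We claim that $\norm{f-\tilde f}_{L^2}\le c_1$ for some $\tilde f\in C_\cF X$.

The set $X$ is the polar in $L^2$ of
\[
Y=\Big\{\sum_{T\in\mathcal T}Th_T:\ h_T\in L^1\cap L^2,\ \sum_T\norm{h_T}_{L^1}\le1\Big\}.
\]
If $\dist(f,tX)>c_1$, there is $h$ with $\norm h_{L^2}=1$ and $\langle f,h\rangle>c_1+t\sup_X\langle\cdot,h\rangle$. By the bipolar theorem, $h\in t^{-1}\norm f_{L^2}\bar Y$. Hence $|\{|h|>s\}|\le C_\cF/(ts)$ for all $s>0$, and
\[
c_1<\langle f,h\rangle\le3^ns+\big(C_\cF/(ts)\big)^{1/2}.
\]
Taking $s=3^{-n}c_1/2$ bounds $t$, which proves the claim.

We now have $\int_Q|\T'\tilde f|\ge2c_1\Gamma$ and $\norm{\T'\tilde f}_{L^2}\le C\Gamma$. By Cauchy--Schwarz, $|\T'\tilde f|\ge c_1\Gamma$ on a subset of $Q$ of measure at least $c$.

\emph{Step 3: periodization.} Put $v=\pm\int_{\rho^\sig}^1P_t*\tilde f\,dt$. For one of the two signs, $\max_{\mathcal G}L_av\ge c_1\Gamma$ on a set $E\subset Q$ with $|E|\ge c$. By Step 2 and \eqref{heat},
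\[
\norm v_{C^{\sig/2}}\le C_\cF,\qquad|L_bv|\le C_\cF\ \ (b\in\cF),\qquad|\nabla L_av|\le C_\cF/\rho\ \ (a\in\mathcal G).
\]
Take a smooth $0\le\chi\le1$ that equals $1$ on $3Q$ and is supported in $4Q$. For any $\ell\in[5,6]$, set
\[
u=\frac2{c_1\Gamma}\sum_{k\in\mathbb Z^n}(\chi v)(\cdot+\ell k).
\]
By \eqref{product}, on the period cell $\ell Q$ we have $L_au=2(c_1\Gamma)^{-1}(\chi L_av+O(C_\cF))$. For large $\Gamma$ it follows that $|L_bu|\le\delta/2$ for $b\in\cF$. Also, $\mu=\max_{\mathcal G}L_au$ satisfies $\mu\ge-\delta/2$ everywhere and $\mu\ge1$ on $E+B_\rho$.

Put $\theta=\min(1,\mu^+)$. Let $a(x)$ be the average of the kernels $a'\in\mathcal G$ with weights proportional to $\exp(tL_{a'}u(x))$. For large $t$ we have $L_{a(x)}u(x)\ge\mu(x)-\delta/2$. Undoing the rescaling completes the proof.
\end{proof}

\subsection{The Environment}

\begin{proof}[Proof of Theorem \ref{thm:nec}]
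Fix $b_0\in\K$, and put $\delta_i=2^{-i}/12$ and $\ep_0=1$. Divide the positive integers into consecutive finite blocks $I_1,I_2,\dots$ with $(1-c_0)^{\#I_k}\le2^{-k}$.

We make the following choices inductively. For $i\in I_k$, first choose $0<\eta_i\le2^{-i}$ so that
\begin{equation}\label{weights}
\frac{\eta_i}{\eta_j}\sup_{a\in\A}\norm{L_au_j}_\infty\le2^{-i}\delta_j\qquad\text{for all }j<i.
\end{equation}
Then obtain $(u_i,\theta_i,a_i,\ell_i)$ from Lemma \ref{lem:block} with $\delta=\eta_i\delta_i$ and $\rho=1/\ep_{k-1}$, taking for $\cF$ the kernel $b_0$ together with the finitely many kernels from which $a_1,\dots,a_{i-1}$ are built. Choose $\ell_i$ so that $1/\ell_1,\dots,1/\ell_i$ are rationally independent. When the block $I_k$ is complete, choose $0<\ep_k\le\ep_{k-1}/2$ with $\ep_k^\sig\sum_{j\in I_k}\norm{u_j}_\infty/\eta_j\le1/k$.

Let $\Omega=\prod_i\R^n/\ell_i\mathbb Z^n$ with its Haar measure, and let $\tau_x\om=(\om_i+x)_i$. No nontrivial character is invariant, so the action is ergodic. From now on $u_i,\theta_i,a_i$ are evaluated at $x+\om_i$. Set
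\[
a=\Big(1-\sum_i\eta_i\Big)b_0+\sum_i\eta_ia_i,\qquad v_k=\sum_{j\in I_k}\frac{u_j}{\eta_j},\qquad e_k=\prod_{j\in I_k}(1-\theta_j).
\]
The kernel $a(x,\cdot,\om)$ is stationary and norm continuous in $x$. It ranges over a norm compact subset of $\K$, so it satisfies (A3).

By Lemma \ref{lem:block}(i),(ii) and \eqref{weights}, $L_{a(x)}(u_j/\eta_j)\ge\theta_j-3\delta_j$. Since $\sum_{j\in I_k}\theta_j\ge1-e_k$, the functions $V_k=\ep_k^\sig v_k(\cdot/\ep_k)$ satisfy
\begin{equation}\label{Vk}
L^{\ep_k}V_k\ge\tfrac34-e_k(\cdot/\ep_k),\qquad|V_k|\le1/k.
\end{equation}
Here $L^\ep$ is the linear operator with kernel $a(x/\ep,y/\ep,\om)$.

By Lemma \ref{lem:block}(iii) and independence, $e_k$ vanishes on $B_{1/\ep_{k-1}}$ with probability at least $1-2^{-k}$. Almost surely this happens for all large $k$. We restrict $\Omega$ to the invariant set of full measure on which, in every ball, $e_k$ vanishes for all large $k$. Define
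\[
f_0=0,\qquad f_k=(1-e_k)f_{k-1}+(-1)^ke_k,\qquad f=\lim_{k\to\infty}f_k.
\]
The function $f$ is stationary and continuous, and $|f|\le1$. So $(a,f)$ is a linear $\K$-environment. Almost surely, for all large $k$, on $B_{1/\ep_k}$ we have $f=f_k$ and hence $(-1)^kf\ge2e_k-1$.

Take $\chi_0$ from Lemma \ref{lem:explicit}, and $c>0$ with $|L_b(c\chi_0)|\le1/4$ for all $b\in\A$. The function $\xi_k=2V_k+c\chi_0-2/k$ belongs to $C_b^2$ and is nonpositive outside $B_1$. By \eqref{Vk},
\[
L^{\ep_k}\xi_k+(-1)^kf(\cdot/\ep_k)\ge\tfrac14\quad\text{in }B_1.
\]
For any solution $u^{\ep_k}$, the difference $(-1)^ku^{\ep_k}-\xi_k$ therefore has no negative minimum. Thus $(-1)^ku^{\ep_k}(0)\ge c-4/k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abp}]
We may replace $\K$ by its closed convex hull. Since $\K^\ep=\K$, letting $\ep\to0$ in \eqref{starscaled} shows that \eqref{star} and (i) are equivalent.

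Assume (i). Extend $G$ by zero, and let $h$ be its barrier from Proposition \ref{prop:barrier}. For $s>0$, $h+s\chi_{B_1}$ is a nonnegative, smooth, strict supersolution, so it lies above $v$. Hence $\sup v\le C\norm{G^\ep}_{L^p}$, and $\ep\to0$ gives (ii). Clearly (ii) implies (iii).

Suppose that \eqref{star} fails. The construction of \eqref{Vk} did not use the existence of limits of the kernels. By Fubini's theorem, for each $k$ there is an $\om$ for which $G_k=e_k(\cdot/\ep_k)$ satisfies $|\{G_k>0\}\cap B_1|\le2^{-k}|B_1|$. The function $V_k+c\chi_0-1/k$ satisfies \eqref{cmi} with $G=G_k$, and its value at the origin is at least $c-2/k$. So (iii) fails.
\end{proof}

\section{Kernels of Bounded Variation Along Rays}\label{sec:var}

\begin{proof}[Proof of Corollary \ref{cor}]
The class $\mathcal V_q$ is convex, norm closed and dilation invariant. A function of finite $q$-variation has a limit at infinity, so each $a(R\,\cdot)$ converges almost everywhere. By Theorems \ref{thm:suff}--\ref{thm:abp}, it suffices to decide when (i) of Theorem \ref{thm:abp} holds.

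\emph{The case $q<2$.} Choose $s>2$ with $1/q+1/s>1$, and put
\[
W_\theta(x,r)=\int_r^\infty\delta u(x,t\theta)\,t^{-1-\sig}dt.
\]
Young's inequality \cite{You} states that $|\int h\,dW|\le C_{q,s}(\norm h_\infty+V_q(h))V_s(W)$ for continuous $W$. In polar coordinates it gives
\[
\sup_{a\in\mathcal V_q}|L_au(x)|\le C_{q,s}(\Lambda+V)\int_{S^{n-1}}V_s(W_\theta(x,\cdot))\,d\theta.
\]
The Fourier transform of $W_\theta(\cdot,r)$ is $-\Phi(r|\theta\cdot\xi|)\,|\theta\cdot\xi|^\sig\hat u$, where $\Phi(t)=2\int_t^\infty(1-\cos t')(t')^{-1-\sig}dt'$. Write $\Phi(t)=\Phi(0)e^{-t^2}+\Psi(t)$.

The first term gives the heat semigroup on the lines parallel to $\theta$. Its $s$-variation in time is bounded on $L^2$ for $s>2$ \cite{JR}. The second term satisfies $|\Psi|+|t\Psi'|\le C\min(t^{2-\sig},t^{-\sig})$. Its variation is bounded on $L^2$ by Plancherel's theorem and the inequality
\[
V_s(h)^2\le V_2(h)^2\le C\int_0^\infty\big(|h|^2+|rh'|^2\big)\frac{dr}r.
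\]
(For the last bound, use Cauchy--Schwarz on increments of logarithmic length at most one, and the Sobolev inequality at the endpoints of the others.) Thus $\norm{V_s(W_\theta)}_{L^2}\le C_s\norm{(-\Delta)^{\sig/2}u}_{L^2}$ uniformly in $\theta$, and (i) follows.

\emph{The case $q\ge2$.} Since $\mathcal V_2\subset\mathcal V_q$, we may take $q=2$. Let $N=2^J$, let $R\ge3$ be an integer, and set
\[
u(x)=N^{-1/2}\sum_{k=1}^NR^{-k\sig}\cos(R^kx_1).
\]
The mean square of $(-\Delta)^{\sig/2}u$ is $1/2$.

For a dyadic interval $I\subset[0,1]$ with $|I|\ge2/N$, let $t_I$ be the tent function of height one on $I$. The functions $b=\sum_I\pm|I|^{1/2}t_I$ vanish at $0$ and $1$. They are uniformly bounded in $C^{1/2}$, because
\[
|b(t)-b(t')|\le C\sum_{j\ge0}2^{-j/2}\min(1,2^j|t-t'|)\le C|t-t'|^{1/2}.
\]
In particular their $2$-variation is bounded. Let $a_0=(\lambda+\Lambda)/2$. Define $a_b=a_0+c\,b(k/N)$ on $R^{-k-1/2}\le|y|<R^{-k+1/2}$ for $1\le k\le N$, and $a_b=a_0$ elsewhere. Then $a_b\in\mathcal V_2$ for small $c$; constants may now depend on $V$. As $R\to\infty$,
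\[
(L_{a_b}-L_{a_0})u(x)=-c'N^{-1/2}\sum_kb(k/N)\cos(R^kx_1)+o(1),
\]
uniformly in $x$ and in the signs, with $c'>0$ independent of $N$.

A lacunary sum $\sum c_k\cos(R^kx_1)$ has mean absolute value at least $c(\sum c_k^2)^{1/2}$; see \cite{Gra}. Also $\sum_kt_I(k/N)^2\ge cN|I|$. Choosing the best signs at each $x$, we find that for large $R$ the mean of $\sup_{\mathcal V_2}|L_au|$ is at least
\[
cN^{-1/2}\sum_I|I|^{1/2}(N|I|)^{1/2}=cJ.
\]
Finally, multiply $u$ by $\chi(x/\rho)$ for a fixed cutoff $\chi$. As $\rho\to\infty$, $L_a(\chi(\cdot/\rho)u)=\chi(\cdot/\rho)L_au+o(1)$ uniformly, and the $\dot H^\sig$ norm of the product is eventually at most $C\rho^{n/2}$. So (i) would force $J\le C$ for every $J$.
\end{proof}

\section{Appendix-- Useful Facts}\label{sec:app}

Nothing in this section uses \eqref{star}. We write $M^\pm=M^\pm_\A$.

\subsection{Explicit Barriers and Kernel Bounds}
Since $a\le\Lambda$, a sufficiently thin slab carries at most half of $\int_{B_r}a$. Hence there is $c_2\in(0,1)$ such that, for all $a\in\A$, $|e|=1$ and $r>0$,
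\begin{equation}\label{nondeg}
\int_{\{|y|\le r,\ y\cdot e\ge c_2r\}}\frac{a(y)}{|y|^{n+\sig}}\,dy\ge cr^{-\sig}.
\end{equation}
Taking $r=1/|\xi|$ shows that the symbol of $-L_a$ is comparable to $|\xi|^\sig$.

We use two further elementary inequalities. For $\chi\in C_c^\infty$ and $v\in C_b^2$,
\begin{equation}\label{product}
|L_a(\chi v)-\chi L_av|\le C(\chi)\norm v_{C^{\sig/2}}.
\end{equation}
This follows by expanding $\delta(\chi v)$, because $1+\sig/2>\sig$. For $h,d>0$ and $0<\gamma\le\sig/4$,
\begin{equation}\label{elem}
\int_0^\infty\min\{1,\ (r/d)^\sig,\ h/r\}\,\frac{dr}r\le C(\gamma)\,(h/d)^\gamma.
\end{equation}
Here one bounds the minimum by $(r/d)^{2\gamma}$ for $r<\sqrt{hd}$, and by $(h/r)^{2\gamma}$ otherwise.

\begin{lem}\label{lem:explicit}
\begin{enumerate}
\item[(i)] For a large integer $k$, $\chi_0=(1-|x|^2)_+^k$ satisfies $M^-\chi_0\ge\chi_0$ outside $B_{1/4}$.
\item[(ii)] For each ball $B$ there is $0\le\chi_B\in C_c^\infty$ with $M^+\chi_B\le-1$ on $\bar B$.
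\item[(iii)] For small $s,d_0>0$, $\chi_1=\min(\dist(x,B_1),1)^s$ satisfies $M^+\chi_1\le-1$ for $1<|x|<1+d_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The claim is clear for $|x|\ge1$. Otherwise let $d=1-|x|^2$. By convexity, $\delta\chi_0(x,y)\ge-2d^k\min(1,k|y|^2/d)$. On the set in \eqref{nondeg}, with $e=x/|x|$ and $r=c_2d/4$, we have $\chi_0(x-y)\ge d^k(1+c_2^2/16)^k$. So for large $k$,
\[
L_a\chi_0(x)\ge d^{k-\sig}\big(c(1+c_2^2/16)^k-Ck^{\sig/2}\big)\ge d^k.
\]

(ii) Let $\chi\ge0$ be smooth and compactly supported, equal to $1-|x|^2$ on $B_{3/4}$ and at most $7/16$ elsewhere. For $|x|\le1/4$ we have $\delta\chi(x,y)\le-c\min(|y|^2,1)$. Translate, dilate and multiply by a constant.

(iii) Let $d=|x|-1$. For $|y|\le d/2$ we have $\delta\chi_1(x,y)\le Csd^{s-2}|y|^2$. For all $y$ we have $\chi_1(x+y)-\chi_1(x)\le d^s((1+|y|/d)^s-1)$. So the positive contributions to $L_a\chi_1(x)$ are $o(1)\,d^{s-\sig}$ as $s\to0$. For small $d$, the jumps into $B_1$ contribute at most $-cd^{s-\sig}$, by \eqref{nondeg} with $e=-x/|x|$ and $r=3d/c_2$.
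\end{proof}

\begin{lem}\label{lem:heat}
Let $a,b\in\A$, and let $P_t$ be the convolution kernel of $e^{tL_b}$. Put $w=(1+|x|)^{-n-\sig}$ and $w_r=r^{-n}w(\cdot/r)$. Then, with $r=t^{1/\sig}$,
\begin{equation}\label{heat}
|\nabla^jP_t|+t|\nabla^jL_aP_t|\le C(j)\,r^{-j}w_r\qquad(j\ge0).
\end{equation}
\end{lem}

\begin{proof}
By scaling we may take $t=1$. The symbol of the jumps with $|y|\le1$ is smooth, has derivatives of polynomial growth, and is at least $c|\xi|^\sig-C$. Their heat kernel is therefore bounded in the Schwartz class, uniformly in $b$. To obtain $P_1$ we convolve it with $e^{-\int\nu}\sum_k\nu^{*k}/k!$, where $\nu=2b|y|^{-n-\sig}\one_{\{|y|>1\}}\le Cw$. Since $w*w\le Cw$, we get $|\nabla^jP_1|\le C(j)w$. The other bound follows from
\[
|L_av(x)|\le C\Big(\sup_{B_1(x)}|D^2v|+|v(x)|+w*|v|(x)\Big).\qedhere
\]
\end{proof}

\subsection{Viscosity Solutions}
Each $a\in\A$ is at least $\lambda/2$ on a fixed fraction of every annulus $B_{2r}\setminus B_r$. The following published results therefore apply to $\A$. The first is the time independent case of the weak Harnack inequality \cite[Theorem 6.1]{SS}, in the form of a growth lemma. The second is \cite[Theorem 5.2]{CS}.

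\begin{thm}\label{cited}
\begin{enumerate}
\item[(i)] There is $c>0$ with the following property. If $v\ge0$ is bounded and lower semicontinuous on $\R^n$, $M^-v\le c$ in $B_1$, and $v\ge1$ on half of $B_{1/4}$, then $v\ge c$ on $B_{1/4}$.
\item[(ii)] Let $I$ be a translation invariant operator, elliptic with respect to $\A$ in the sense of \cite[Definition 3.1]{CS}. If $Iu\ge0\ge Iv$ in a bounded open set and $u\le v$ outside it, then $u\le v$ everywhere.
\end{enumerate}
\end{thm}

Perron's method for nonlocal equations without a comparison principle was developed by Mou \cite{Mou}. We need the following variant, which retains maximality.

\begin{lem}\label{perron}
Let $F$ be one of the operators $F^\ep_z(\cdot,\cdot,\om)-l$, and suppose $|F(0,\cdot)|\le C_1$.
\begin{enumerate}
\item[(i)] The supremum $u$ of all subsolutions of $F\ge0$ in $D$ that are at most $g$ outside $D$ solves $F(u)=0$ in $D$, and it equals $g$ outside $D$.
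\item[(ii)] The supremum $u$ of all subsolutions of $F\ge0$ in $D$ that are nonpositive on $\R^n$ is itself such a subsolution, and it vanishes outside $D$. We call it the obstacle solution.
\end{enumerate}
In both cases $u$ has a bound and a modulus of continuity that depend only on $n,\sig,\lambda,\Lambda,C_1,D$ and $g$.
\end{lem}

\begin{proof}
In case (ii) put $g=0$. Call the competing subsolutions admissible. They are continuous, and they are closed under finite maxima. So $u$ is lower semicontinuous.

\emph{Boundary values.} Let $D\subset B$, $x_0\notin D$ and $\eta>0$. Take a ball $B_\rho(x_1)$ outside $D$ whose closure contains $x_0$, so small that $|g-g(x_0)|\le\eta$ on $B_{2\rho}(x_1)\setminus D$. By Lemma \ref{lem:explicit}, for large $K$ the function
\[
\max\Big\{g(x_0)-\eta-K\chi_1\Big(\frac{\cdot-x_1}\rho\Big),\ -\norm g_\infty-(C_1+1)\chi_B\Big\}
\]
is admissible. The corresponding minimum, with the signs of the corrections reversed, is made in $D$ of strict classical supersolutions. It therefore lies above every admissible function. It follows that $u$ is bounded, equals $g$ outside $D$, and has a uniform modulus of continuity at $\partial D$.

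\emph{Supersolution property.} Suppose $\phi\in C_b^2$ touches $u$ from below at $x_0\in D$ and $F(\phi,x_0)>0$. In case (ii) suppose also that $u(x_0)<0$. After making the contact strict, we find $B_r(x_0)\Subset D$ and $s>0$ such that $F(\phi,\cdot)>0$ in $B_r(x_0)$ and $\phi+2s\le u$ outside it. In case (ii) we also arrange $\phi+s\le0$. By compactness, some admissible $w$ exceeds $\phi+s$ on $\bar D\setminus B_r(x_0)$. Then $\max(w,\phi+s)$ is admissible and exceeds $u$ at $x_0$, a contradiction.

If $u(x_0)=0$ in case (ii), then $\phi$ has a global maximum at $x_0$, so $M^-\phi(x_0)\le0$. Thus $M^-u\le C_1$ in $D$ in both cases, and $F(u)\le0$ in case (i).

\emph{Interior continuity.} We run the usual decay of oscillation \cite[Section 12]{CS} with one change. At a given scale let $u_-\le u\le u_+$ be the current bounds on a ball. If $u\ge(u_-+u_+)/2$ on half of the concentric ball of one quarter the radius, apply Theorem \ref{cited}(i) to $(u-u_-)_+$. Otherwise apply it to $(u_+-w)_+$ for each admissible $w$. This is possible because $M^+w\ge-C_1$, and because $w\le u$ supplies both the measure condition and the usual bound on the tail lost in the truncation. The improvement is uniform in $w$, so it passes to the supremum.

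Hence $u$ satisfies a uniform interior H\"older estimate, which together with the boundary estimate gives the modulus of continuity. By Dini's theorem, $u$ is a locally uniform increasing limit of admissible functions. It is therefore a subsolution.
\end{proof}

\end{document}
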